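\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\va}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\def\pf{\noindent{\bf Proof.\quad}}
\def\endpf{\hfill$\Box$\medskip}
\def\step#1{\smallskip\noindent{\it #1}}

\begin{document}
\title{Point defect structure for the heat flow of\\ nematic directors in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a structure theorem for the director equation of nematic liquid crystals with the fluid at rest, that is, for the heat flow of harmonic maps from $\R^3$ or $\mathbb T^3$ into $S^2$. For every initial map of finite energy and every $\eta>0$ there is a global weak solution such that (i) the energy inequality holds; and (ii) on an open set of times whose complement has measure less than $\eta$, the solution is smooth except for finitely many moving point defects of degree $\pm1$. The main step shows that every other singularity is dynamically unstable.
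\end{abstract}

\section{Introduction}

This paper concerns the singularities of a nematic director field on $M=\R^3$ or on a flat torus $M=\mathbb T^3$. The simplified Ericksen--Leslie system for a velocity $u$, a pressure $p$ and a director $d$ with values in $S^2$ reads
\begin{equation}\label{EL}
u_t+u\cdot\nabla u-\nu\Delta u+\nabla p=-\Delta d\cdot\nabla d,\quad \nabla\cdot u=0,\quad
d_t+u\cdot\nabla d=\Delta d+|\nabla d|^2d .
\end{equation}
If the fluid is held at rest, the director solves the heat flow of harmonic maps:
\begin{equation}\label{HF}
d_t=\Delta d+|\nabla d|^2d,\qquad d|_{t=0}=d_0 .
\end{equation}

The analysis of (\ref{EL}) goes back to Lin--Liu \cite{LL}. In dimension two, Lin--Lin--Wang \cite{LLW} built global weak solutions that are smooth away from finitely many times. In dimension three, Huang--Wang \cite{HW} showed that $\|\nabla\times u\|_{L^\infty}+\|\nabla d\|_{L^\infty}^2$ fails to be integrable up to a first singular time $T_*$, and singularities do occur \cite{HLLW}. For directors in a hemisphere, Lin--Wang \cite{LW16} obtained global weak solutions.

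What a solution looks like after $T_*$ is poorly understood, even for (\ref{HF}). Chen--Struwe \cite{CS} constructed a weak solution whose singular set has locally finite three-dimensional parabolic measure. This bound allows singular curves at every time. The picture one expects comes from energy minimizers: their singularities are isolated \cite{ScU}, and each is a hedgehog $Qx/|x|$ with $Q\in O(3)$, by Brezis--Coron--Lieb \cite{BCL}. Time slices of a flow are not minimizing, however, and stationary harmonic maps can have other singularities. There are point defects of higher degree, and points at which the rescaled energy concentrates on rays \cite{HLP}. For suitable targets the singular set need not even be discrete \cite{JLY}. We show that the hedgehog picture nevertheless holds at most times for a suitably chosen solution.

Let $\mathcal X=\{d:M\to S^2:\nabla d\in L^2\}$ and $E(d)=\frac12\int_M|\nabla d|^2$. By a {\it weak solution} we mean an $S^2$-valued distributional solution of (\ref{HF}) that satisfies, for every $t$,
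\begin{equation}\label{EI}
E(d(t))+\int_0^t\!\!\int_M|d_t|^2\le E(d_0).
\end{equation}
A point $a$ is a {\it hedgehog} of $v\in\mathcal X$ if $v(a+rx)\to Qx/|x|$ strongly in $H^1_{loc}$ as $r\to0$, for some $Q\in O(3)$. A weak solution has {\it only point defects} on an open interval $I$ if there are disjoint, locally $C^{1/2}$ curves $a_1,\dots,a_m:I\to M$, $m\ge0$, such that
\begin{itemize}
\item $d$ is smooth on $M\times I$ away from these curves, and $|\nabla d|\le C/|x-a_i(t)|$ near them, locally uniformly in $t$;
\item $d(t)$ has degree $\pm1$ about $a_i(t)$ for every $t\in I$, and $a_i(t)$ is a hedgehog of $d(t)$ for almost every $t\in I$.
\end{itemize}

\begin{theorem}\label{main}
For every $d_0\in\mathcal X$ and $\eta>0$, there exist a global weak solution $d$ of (\ref{HF}) and an open set $\mathcal T\subset(0,\infty)$ with $|(0,\infty)\setminus\mathcal T|<\eta$, such that $d$ has only point defects on each component of $\mathcal T$.
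\end{theorem}

This is an analogue of Leray's structure theorem \cite{Leray}. It has two limitations. The solution depends on $\eta$, and we do not prove that the exceptional times can be made a null set. Also, we do not treat the coupled system (\ref{EL}), for which we cannot control the energy flux $|u||\nabla d|^2$.

The proof rests on a dynamical version of the Brezis--Coron--Lieb theorem. Put $e(d)=\frac12|\nabla d|^2$ and $T(d)=e(d)I-\nabla d\odot\nabla d$. We call $d\in\mathcal X$ {\it admissible} if, for some $f\in L^2$,
\begin{equation}\label{adm}
\Delta d+|\nabla d|^2d=f,\qquad \int T(d):\nabla X=\int f\cdot\partial_Xd\quad\hbox{for all }X\in C_c^\infty .
\end{equation}
When $f=0$, this says that $d$ is a stationary harmonic map. A point $x$ is {\it singular} for $d$ if its density $\lim_{r\to0}r^{-1}\int_{B_r(x)}e(d)$ is positive.

\begin{theorem}\label{unstable}
If $d_0$ is admissible and has a singular point that is not a hedgehog, then (\ref{HF}) has a weak solution with $E(d(t))\le E(d_0)-c\sqrt t$ for some $c>0$ and all small $t>0$.
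\end{theorem}

Non-uniqueness for (\ref{HF}) was found by Coron \cite{Coron} for harmonic maps that are not stationary; see also \cite{BCGS,Hong}. Homogeneous data were studied by Deruelle--Lamm \cite{DL}, using the expander functional that Ilmanen \cite{Il} introduced for mean curvature flow. We use that functional when the blow-up of $d_0$ carries no rays. When it does carry a ray, we cut the ray at an arbitrarily small scale and show that the cut outruns the parabolic scale.

Both arguments need the blow-up to be unique, which we prove as an auxiliary lemma. Its proof follows the scheme of Simon \cite{Simon}. It borrows the choice of slices from Lin \cite{Lin}, the use of the conservation law on necks from Lin--Rivi\`ere \cite{LR}, and the splitting into holomorphic and antiholomorphic energy from Topping \cite{T1,T2} and Waldron \cite{Wal}.

Theorem \ref{main} lowers the Chen--Struwe dimension bound by one on $\mathcal T$, and it continues classical solutions past their blow-up time.

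\begin{corollary}\label{cor}
The singular set of $d$ in $M\times\mathcal T$ has locally finite two-dimensional parabolic Hausdorff measure. If $\nabla d_0\in H^3$, then $d$ can be chosen to agree with the classical solution on its maximal interval $[0,T_*)$, with $(0,T_*)\subset\mathcal T$.
\end{corollary}

\section{Some lemmas}

We identify maps on $\mathbb T^3$ with periodic maps. Consider the Ginzburg--Landau flow
\begin{equation}\label{GL}
d_t=\Delta d+\va^{-2}(1-|d|^2)d .
\end{equation}
For it we put $F=(1-|d|^2)^2/(4\va^2)$, $e=\frac12|\nabla d|^2+F$ and $T=eI-\nabla d\odot\nabla d$. Data in $\mathcal X$ give a solution with $|d|\le1$, smooth for $t>0$, for which $\int e(t)+\int_0^t\!\int|d_t|^2$ is constant. If $\va\to0$ and the data converge in $H^1$, a subsequence converges to a weak solution of (\ref{HF}) \cite{Chen}. Solutions of (\ref{GL}) satisfy
\begin{equation}\label{id}
\frac d{dt}\int\psi e+\int\psi|d_t|^2=\int\psi_te-\int d_t\cdot\partial_{\nabla\psi}d,\qquad
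\int T:\nabla X=\int d_t\cdot\partial_Xd .
\end{equation}
With $\xi=\xi_{x_0,b}=\exp(-(1+|x-x_0|^2/b^2)^{1/2})$, Gronwall's inequality gives
\begin{equation}\label{loc}
\int\xi e(t)+\int_{t'}^t\!\!\int\xi|d_t|^2\le C\int\xi e(t')\qquad(0\le t-t'\le10b^2).
\end{equation}

We use the following known results. Here $P_r=B_r(x)\times(t-r^2,t]$.
\begin{itemize}
\item[(A)] \cite{Struwe,CS} For solutions of (\ref{GL}),
$$\mathcal G(x,t;r)=\frac1{\sqrt\pi\,r}\int e(x',t-r^2)\,e^{-|x'-x|^2/4r^2}dx'$$
is nondecreasing in $r$. Its increments dominate a Gaussian integral of $|(x'-x)\cdot\nabla d+2(t'-t)d_t|^2$.
\item[(B)] \cite{CS,LWbook} If $r^{-3}\int_{P_r}e\le\epsilon_0$, then $\sup_{P_{r/2}}e\le Cr^{-5}\int_{P_r}e$. If this holds along a sequence $\va\to0$, then on $P_{r/4}$ we have $F\to0$ uniformly, and $d,\nabla d$ subconverge uniformly to a smooth solution of (\ref{HF}) and its gradient.
\item[(C)] \cite{LW99,LW02} Suppose solutions with $\va\to0$ and locally bounded energy converge weakly, but their energy densities do not converge in $L^1_{loc}$. Then suitable parabolic rescalings converge to a nonconstant harmonic map $\R^2\to S^2$ of finite energy, extended constantly in time and in the third direction.
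\item[(D)] \cite{Mo1,Mo2} If $d$ is admissible and $r^{-1}\int_{B_r}e+r\int_{B_r}|f|^2\le\epsilon_0$, then $r\int_{B_{r/2}}|\nabla^2d|^2$ is at most a constant times this quantity.
\item[(E)] \cite{BCL} Let $\omega:S^2\to S^2$ be nonconstant and harmonic, and extend it homogeneously. The extension minimizes energy only if it is $Qx/|x|$. If it is stationary and $\deg\omega=\pm1$, then it is $Qx/|x|$.
\item[(F)] \cite{T1} If $v\in W^{2,2}(S^2,S^2)$ has tension field $\tau$ and $\frac12\int|\nabla v|^2-4\pi|\deg v|$ is small enough, then this quantity is at most $C\|\tau\|_{L^2}^2$.
\end{itemize}

The first lemma is known (cf.\ \cite{LW02}); we include a short proof.

\begin{lemma}\label{pot}
For solutions of (\ref{GL}) with bounded initial energy, $F\to0$ in $L^1_{loc}(M\times[0,\infty))$ as $\va\to0$.
\end{lemma}

\pf Suppose not. By the maximal inequality there are times $t_k$, bounded away from $0$, at which $\int_KF\ge c$ for a compact set $K$ and $\sup_hh^{-1}\int_{t_k-h}^{t_k}\|d_t\|_2^2\le C$. Let $\mu$ and $\mu'$ be the limits of $e(t_k)dx$ and $F(t_k)dx$.

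If $\liminf_{r\to0}\mu(B_r(x))/r$ is small, then (\ref{id}) shows that (B) applies on a cylinder with top at $(x,t_k)$. So $\mu'$ vanishes near $x$. Hence $\mu'$ is carried by a set of finite $\mathcal H^1$ measure.

On the other hand, $T:\nabla(x/|x|)\ge2F/|x|$. Thus (\ref{id}) gives $\int|x-x_0|^{-1}d\mu'<\infty$ locally, and $\mu'(B_r(x_0))=o(r)$ for every $x_0$. Therefore $\mu'=0$, a contradiction.\endpf

Now let $d$ be admissible, and put $\theta(x,r)=r^{-1}\int_{B_r(x)}e$. By (\ref{adm}), $\sqrt{\theta(x,r)}+C\|f\|_{L^2(B_R(x))}\sqrt r$ is nondecreasing for $r\le R$. Hence $\theta\le\Lambda$ for all $r\le1$. By (D), the singular set is compact and $\mathcal H^1$-null, and $d\in W^{2,2}_{loc}$ outside it.

Put $v(y,s)=d(e^sy)$ and $g=e^{2s}f(e^sy)$ for $y\in S^2$. Write $\nabla$ for the gradient on $S^2$, $D$ for the full gradient, and $\Phi$ for the trace-free part of $\nabla v\odot\nabla v$. Then
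\begin{equation}\label{cyl}
v_{ss}+v_s+\Delta v+|Dv|^2v=g,\qquad \dv(v\times\nabla v)=v\times g-(\partial_s+1)(v\times v_s),
\end{equation}
and $g\perp v$. For a function $\varphi$ and a vector field $X$ on $S^2$, stationarity reads
\begin{align}
\frac d{ds}\int\frac\varphi2(|\nabla v|^2-|v_s|^2)&=\int\varphi(|v_s|^2-g\cdot v_s)-\int v_s\cdot\partial_{\nabla\varphi}v,\label{rad}\\
\int\Phi:\nabla X&=\Big(\frac d{ds}+1\Big)\int v_s\cdot\partial_Xv+\frac12\int|v_s|^2\dv X-\int g\cdot\partial_Xv.\label{tan}
\end{align}
Set $A(s)=\frac12\int|\nabla v|^2$, $R(s)=\int|v_s|^2$ and $h=A-R/2$. Then $h'=R-\int g\cdot v_s$. Taking $X=x$ on balls in (\ref{adm}) gives $h(s)=\theta(0,e^s)+O(e^{s/2})$.

\begin{lemma}\label{loj}
There are $c,C>0$, depending only on $\Lambda$, with the following property. If $\|v_s\|_2+\|g\|_2\le\delta$ on $S^2\times(s_0-3,s_0+3)$, with $s_0\ll0$, then ${\rm dist}(h(s_0),4\pi\mathbb Z)\le C\delta^{1+c}$.
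\end{lemma}

\pf Rescale so that $s_0=0$. We may assume that $\delta$ is small. Let $\varrho(x)$ be the largest $r\le c$ such that $\theta$ is below a fixed small constant on every ball contained in $B_r(x)$. It is Lipschitz. By (D), $Dv$ is small in $L^3$ on balls of radius $c\varrho$. Differentiate the first equation of (\ref{cyl}) in $s$ and test with $\varphi^2v_s$, where $\varphi$ cuts off such a ball. Since $v\cdot v_s=0$, the nonlinear term is $\int\varphi^2|Dv|^2|v_s|^2$, which Sobolev's inequality absorbs. Summing over a Whitney cover, we find that
$$G=(|v_s|+|g|+\varrho|Dv_s|)1_{|s|<2}\quad\hbox{satisfies}\quad\|G\|_2\le C\delta .$$
Let $G^*$ be the maximal function of $G$ over products of discs and intervals. It is bounded in $L^2$ by $C\delta$. For $|s|<1$ put
$$\delta_s^2=\delta^2+\|G^*(\cdot,s)\|_2^2+\sup_\ell\frac1\ell\int_{s-\ell}^{s+\ell}\|G(\cdot,s')\|_2^2\,ds' .$$
Then $|\{s:\delta_s>t\}|\le C\delta^2/t^2$. Almost every slice avoids the singular set and lies in $W^{2,2}(S^2)$.

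\smallskip\noindent{\bf Claim.} There are $\sigma\in(0,\frac12]$ and $\delta_0>0$ such that, for almost every $s$ with $\delta_s\le\delta_0$, some integer $N$ satisfies $|A(s)-4\pi N|\le C\delta_s^{1/2}$, and:
\begin{itemize}
\item[(i)] either $|A(s)-4\pi N|\le C\delta_s^{1+c}$, or $\|v(\cdot,s)-p\|_2\le C\delta_s^\sigma$ for some $p\in S^2$;
\item[(ii)] whenever $\|v(\cdot,s)-p\|_2\le C\delta_s^\sigma$, we have $|\frac12\int|\nabla v|^2(1-v\cdot p)-4\pi N|\le C\delta_s^{1+c}$.
\end{itemize}

We first deduce the lemma. Since $A(s)=h(0)+O(\delta^2+R(s))$, the integer $N$ does not depend on $s$. Take a slice with $\delta_s\le C\delta$. If the first alternative of (i) holds there, we are done. Otherwise $\|v(\cdot,s)-p\|_2\le C\delta^\sigma$ for all $|s|<1$. Let $\beta(s)\ge0$ be a bump function of integral one, and test (\ref{cyl}) with $\beta p$:
$$\int\beta|Dv|^2v\cdot p=\int(\beta g+(\beta'-\beta)v_s)\cdot(p-v)=O(\delta^{1+\sigma}).$$
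Now integrate (ii) against $\beta$. We have $\int\delta_s^{1+c}ds\le C\delta^{1+c}$ for $c<1$, and the slices with $\delta_s>\delta_0$ contribute $O(\delta^2)$. The lemma follows.

To prove the Claim, fix the slice, move it to $s=0$, write $\delta$ for $\delta_s$, and put $L=\log(1/\delta)$. The energy of the slice is bounded.

\step{Step 1: scales.} Fix a small $\epsilon'>0$. Choose discs $D(y_i,\lambda_i)$ with $\lambda_i\le c$ one after another, each of least radius among the discs that carry energy $\epsilon'$ and miss its predecessors. Their number is bounded. Put $\rho(y)=\min\{c,\min_i(|y-y_i|+\lambda_i)\}$. A disc of radius $r\le c$ with energy at least $\epsilon'$ meets a chosen disc of radius at most $r$. So $D(y,\rho(y)/4)$ has energy less than $\epsilon'$.

Apply (\ref{rad}) with a cut-off for this disc. For $|s|\le\ell$, its left side changes by at most $C\delta\ell/\rho$, while $\int_{|s|<2\ell}R\le C\delta^2\ell$. By monotonicity of $\theta$,
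\begin{equation}\label{scale}
\varrho(y,s)\ge c\rho(y)\qquad\hbox{for }|s|\le\min\{\tfrac12,\delta^{-1/2}\rho(y)\}.
\end{equation}
Hence the tension field $\tau$ of the slice satisfies $\rho|\tau|\le CG^*$. For $|s|\le\ell$, with $\ell$ in the range of (\ref{scale}), we also have
\begin{equation}\label{var}
|v(y,s)-v(y,0)|\le C\ell G^*(y),\qquad|\nabla v(y,s)-\nabla v(y,0)|\le V(y):=C\ell G^*(y)/\rho(y).
\end{equation}
Cover $S^2$ by discs $Q$ of radius $c\rho_Q$, where $\rho_Q$ is the value of $\rho$ at the centre, such that the doubles $2Q$ have bounded overlap. After dilating $Q$ to unit size, $\|\tau\|_{L^2(2Q)}\le C\delta$. The two-dimensional small energy estimate then gives $\|\nabla^2v\|_{L^2(2Q)}\le C$.

\step{Step 2: necks.} We construct a set $K\subset S^2$ that meets at most $CL$ of the discs $Q$ and satisfies
\begin{equation}\label{neck}
\int_{S^2\setminus K}|\nabla v|^2\le C\delta^2,\qquad\int_{\partial K}|\nabla v|\le C\delta .
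\end{equation}
Consider the dyadic annuli about $y_i$ with radii between $\lambda_i$ and $c$. Call one {\it quiet} if, on it and on its neighbours, $\rho\ge c|y-y_i|$ and the energy is below a small constant $\epsilon''$. All but boundedly many are quiet.

Let $U$ be a quiet annulus of radius $r$. Test the second equation of (\ref{cyl}) with a radial cut-off that falls from $1$ to $0$ across $U$, times a bump in $s$ of width $cr$ and integral one. The right side is at most $Cr\inf_UG^*$. By (\ref{var}), replacing the average in $s$ by the value at $s=0$ costs $C\|G^*\|_{L^2(U)}$. The flux of $v\times\nabla v$ through the circles of $U$ varies by at most $\int_U|\tau|$. So each of these fluxes is at most $C\|G^*\|_{L^2(U)}$.

On a maximal run of quiet annuli use conformal cylinder coordinates $(t,\phi)$, and put $\alpha=v\times v_t-i\,v\times v_\phi$. Then $|\alpha|=|\nabla v|$ and $|(\partial_t+i\partial_\phi)\alpha|\le C(|\tau|+|\nabla v|^2)$. The mean of $\alpha$ in $\phi$ is a multiple of the flux, plus $O(\oint|v_\phi|^2)$. On functions of mean zero in $\phi$, the operator $\partial_t+i\partial_\phi$ is bounded below by $1$ in $L^2$. Choose a cut-off $\psi(t)\le1$ that equals $1$ at distance at least $CL$ from the ends of the run. We can arrange that $|\psi'|\le\psi/2$, except on the two end annuli, where $\psi+|\psi'|\le C\delta$. Bounding $\int|\nabla v|^4$ by Ladyzhenskaya's inequality and the small energy estimate, we obtain
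$$\int\psi^2|\nabla v|^2\le C\delta^2+C\epsilon''\int\psi^2|\nabla v|^2 .$$
Thus $\{\psi=1\}$ has energy at most $C\delta^2$. Shrink it slightly so that $\oint|\nabla v|\le C\delta$ on its two boundary circles. Remove these sets from $S^2$ to get $K$. Runs shorter than $CL$ are kept in $K$.

\step{Step 3: orientation.} Let $a=|\partial v|$ and $b=|\bar\partial v|$, normalized so that $a^2+b^2=\frac12|\nabla v|^2$ and $a^2-b^2=J$, the Jacobian. Put $m=\min(a,b)$. Then $|\Phi|$ is comparable to $ab$, and $\frac12|\nabla v|^2=|J|+2m^2$.

Let $\zeta$ be a section of a Hermitian line bundle with curvature $\mathcal K$. Put $\psi=\nabla_1\zeta+i\nabla_2\zeta$ and $j={\rm Im}(\bar\zeta\nabla\zeta)$. Then $\frac12\nabla|\zeta|^2=(j_2,-j_1)+O(|\zeta||\psi|)$. Dividing by $t^2+|\zeta|^2$ and taking the divergence gives
\begin{equation}\label{boch}
\tfrac12\Delta\log(t^2+|\zeta|^2)=\frac{t^2(|\nabla\zeta|^2-|\psi|^2)}{(t^2+|\zeta|^2)^2}+O(|\mathcal K|)+\dv O(|\psi|/t).
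\end{equation}
This applies to $\partial v$, and with the opposite orientation to $\bar\partial v$, with $|\psi|\le C|\tau|$ and $|\mathcal K|\le C(1+|\nabla v|^2)$. Test it with a cut-off on $Q$, dilated to unit size. For $\delta\le t\le1/\delta$ we get
\begin{equation}\label{sub}
\int_{Q\cap\{a\le2t\}}|\nabla a|^2+\int_{Q\cap\{b\le2t\}}|\nabla b|^2\le CLt^2 .
\end{equation}

Next multiply $\partial v$ by a holomorphic section whose norm is $P=\prod_i|y-y_i|\le C\rho$. The product $\zeta$ has $\|\psi\|_{L^2(S^2)}\le C\delta$. By (\ref{boch}), $w=\frac12\log(\delta^2+|\zeta|^2)$ satisfies $\Delta w\ge-f_1+\dv f_2$ with $\|f_1\|_1+\|f_2\|_2\le C$. Since $S^2$ is closed, $\Delta w-\dv f_2$ is bounded in $L^1$. The inequalities of Brezis--Merle \cite{BM} and Trudinger give $\int e^{c|w-\bar w|}\le C$, where $\bar w$ is the mean. Do the same for $\bar\partial v$. If one of the two means is at least $\frac14\log\delta$, then
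\begin{equation}\label{alt}
|\{\max(a,b)\le\delta^{1/3}\}|\le C\delta^c .
\end{equation}
Otherwise $P|\nabla v|\le C\delta^{1/5}$, and hence $|\nabla v|\le C\delta^{1/10}$, outside a set of measure $C\delta^c$. Then $\int|\nabla v|\le C\delta^\sigma$ for some $\sigma\in(0,\frac12]$, and so $\|v-p\|_2\le C\delta^\sigma$ for some $p\in S^2$.

Put $\kappa=\sigma/5$. Call $Q$ {\it small} if $\rho_Q\le\delta^\kappa$, and {\it large} otherwise. We estimate the dilation invariant quantity $\mu_Q^2=\sup_tt^2|Q\cap\{m>t\}|$. Let $\bar\Phi$ be the average of $\Phi$ against a bump in $s$ of width $\ell=\frac14\min(1,\delta^{-\kappa}\rho_Q)$. By (\ref{tan}), $\dv\bar\Phi=f_3+\nabla f_4$ with $\|f_3\|_1\le C\delta/\ell$ and $\|f_4\|_1\le C\delta^2$. On trace-free symmetric tensors over $S^2$, the divergence is elliptic and injective. Therefore
$$\bar\Phi=\Phi_1+\Phi_2,\qquad\|\Phi_1\|_{L^{2,\infty}}\le C\delta/\ell,\qquad\|\Phi_2\|_{L^{1,\infty}}\le C\delta^2 .$$
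By (\ref{var}), $ab\le C(|\bar\Phi|+\max(a,b)V+V^2)$ on $Q$, and $\int_QV^2\le C\delta^{2-2\kappa}$. So at each point either $m\le CV$ or $m\max(a,b)\le C|\bar\Phi|$. Since $\int_Q|\Phi_1|\le C\rho_Q\delta/\ell$, we conclude that
\begin{equation}\label{mu}
\mu_Q^2\le C\delta\ \hbox{ for all }Q,\qquad\mu_Q^2\le C\delta^{1+c}\ \hbox{ if $Q$ is small or (\ref{alt}) holds.}
\end{equation}
In the last case, for large $Q$, we use that $|\Phi_1|$ has integral at most $C\delta^{1+c}$ over the set in (\ref{alt}). Outside that set, $m\le C(V+\delta^{-1/3}|\Phi_1|+|\Phi_2|^{1/2})$.

\step{Step 4: degrees.} Let $\chi_+=a/(b+\delta/\rho)$ and $\chi_-=b/(a+\delta/\rho)$. On $\{1<\chi_+<2\}$,
$$|\nabla\chi_+||\nabla v|\le C(|\nabla a|+|\nabla b|+\delta/\rho^2).$$
Dilate $Q$ to unit size. The part of this set where $t\le a<2t$ has $b\ge t/4$ or $t\le4\delta$, so its measure is at most $C(\mu_Q^2+\delta^2)/t^2$. Apply (\ref{sub}) and Cauchy--Schwarz for each dyadic $t\in[\delta,1/\delta]$. The set $\{a>1/\delta\}$ has measure at most $C\delta^2$. We obtain
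\begin{equation}\label{per}
\int_{Q\cap\{1<\chi_\pm<2\}}|\nabla\chi_\pm||\nabla v|\le CL^{3/2}(\mu_Q+\delta),\qquad\int_Qm^2\le CL(\mu_Q^2+\delta^2),
\end{equation}
where the second bound also uses the $L^4$ bound on $\nabla v$.

For $\lambda\in(1,2)$ let $\Omega_\pm=K\cap\{\chi_\pm>\lambda\}$. Let $n_\pm$ be the function on the target that counts preimages in $\Omega_\pm$. As $J$ has a fixed sign on $\Omega_\pm$, the measure $|\nabla n_\pm|$ is dominated by the image under $v$ of $|\nabla v|\,d\mathcal H^1$ on $\partial\Omega_\pm$. Use the coarea formula to choose $\lambda$ so that the small discs and the large discs each contribute at most a constant times the corresponding sum in (\ref{per}).

The functions $n_\pm$ take integer values. By the isoperimetric inequality there are integers $N_\pm$ with $\int|n_\pm-N_\pm|\le C(\int|\nabla n_\pm|)^2$. On $K\setminus(\Omega_+\cup\Omega_-)$ we have $|\nabla v|^2\le C(m^2+\delta^2/\rho^2)$. With $N=N_++N_-$, the area formula, (\ref{neck}) and (\ref{per}) give
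$$|A-4\pi N|\le CL^5\max_Q(\mu_Q^2+\delta^2).$$
In view of (\ref{mu}), this proves the first assertion of the Claim and (i).

Suppose now that $\|v-p\|_2\le C\delta^\sigma$. Interpolating with the $C^{1/2}$ bound on dilated discs shows that every large $Q$ is mapped into the cap of radius $C\delta^\kappa$ about $p$. Repeat the last computation with the weight $1-v\cdot p$. This weight has mean one on the target and is at most $C\delta^{2\kappa}$ on the cap. Outside the cap, only the small discs and $\partial K$ contribute to $|\nabla n_\pm|$, so we use the relative isoperimetric inequality there. The total error is $CL^5(\delta^{1+c}+\delta^{1+2\kappa})$. This proves (ii) with a smaller $c$.\endpf

\begin{lemma}\label{cone}
Let $0$ be a singular point of an admissible map $d$, with density $\Theta$. Then $\Theta\ge4\pi$. There are a homogeneous extension $\omega$ of a smooth harmonic map $S^2\to S^2$, finitely many rays $\Gamma_i$ from $0$ (possibly none), and numbers $\theta_i>0$, such that as $r\to0$
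$$d(r\cdot)\to\omega\ \hbox{ in }L^2_{loc},\qquad e(d(r\cdot))dx\rightharpoonup e(\omega)dx+\sum_i\theta_i\mathcal H^1|_{\Gamma_i}.$$
Away from $0$ and the rays, the convergence is locally uniform and strong in $H^1$. If there are no rays, then for some $\gamma\in(0,1)$ and all small $|x|$ and $r$,
\begin{equation}\label{rate}
|d-\omega|\le C|x|^\gamma,\qquad\int_{B_r}|\nabla(d-\omega)|^2\le Cr^{1+2\gamma},\qquad\|\nabla d\|^2_{L^6(B_{2r}\setminus B_r)}\le C/r .
\end{equation}
\end{lemma}

\pf We have $h\to\Theta$ as $s\to-\infty$, $h'\ge\frac12(R-\|g\|_2^2)$, and $\int_{-\infty}^s\|g\|_2^2\le Ce^s$. So $H(s)=\int_{-\infty}^sR+e^s$ is finite, and $H\le2(h-\Theta)+Ce^s$. Apply Lemma \ref{loj} with $\delta^2=C(H(s+3)-H(s-3))$. It shows first that $\Theta\in4\pi\mathbb Z$, and then that $H(s-3)\le C\delta^{1+c}$.

With $H_j=H(-6j)$, this gives $H_j\le C(H_j-H_{j+1})^{(1+c)/2}$. Hence
$$\sum_j(H_j-H_{j+1})^{1/2}\le C\sum_j(H_j-H_{j+1})H_j^{-1/(1+c)}<\infty .$$
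Thus $v(\cdot,s)$ converges in $L^2(S^2)$. By (\ref{rad}), the rescaled energy measures converge to the cone over a measure on $S^2$. By (D), the convergence is strong and locally uniform away from finitely many atoms of that measure. The limit map is harmonic on $S^2$ minus these atoms, and it extends smoothly \cite{SaU}.

If there are no rays, then $\varrho\ge c$ on all the rescaled annuli near $0$. A typical slice has $\|\tau\|_2\le C\delta$, degree $\deg\omega$, and energy close to $\Theta=4\pi|\deg\omega|$. So (F) gives $H(s-3)\le C\delta^2$, and $H$ decays exponentially. Interpolation with the bounds from (D) yields (\ref{rate}).\endpf

\section{Proof of Theorem \ref{unstable}}

Let the singular point be $0$, and let $\omega$ and $\Gamma_i$ be as in Lemma \ref{cone}. Suppose first that there are rays. Write $x=(y,z)\in\R^2\times\R$, let $\Gamma_1$ be the positive $z$-axis with unit vector $e_3$, and let $\Gamma$ be the union of the closed rays.

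Call a sequence of solutions of (\ref{GL}) with $\va\to0$ {\it adapted} if its initial values satisfy three conditions: they converge to $\omega$ in $L^2_{loc}$; $\int_{B_R}e\le\Lambda R^3$ for $R\ge1$; and every limit of their energy measures is at most $\Lambda|x|^{-2}dx$ outside $\Gamma$. For a small number $b>0$ set
$$\mathcal M(\rho)=(b\rho)^{-3}\int_{(b\rho)^2}^{2(b\rho)^2}\!\!\int_{B_{b\rho}(\rho e_3)}e .$$
The next lemma says that a gap in the ray at distance $1$ reaches distance $2$ by time $8b^2$.

\begin{lemma}\label{cut}
There is an absolute constant $\epsilon_1>0$ with the following property. If $b$ is small, depending on $\omega,\Gamma,\Lambda$, then every adapted sequence with $\limsup\mathcal M(1)\le\epsilon_1$ satisfies $\limsup\mathcal M(2)\le Cb$.
\end{lemma}

\pf All estimates below are for the upper limit along the sequence. Put $q=T_{11}+T_{22}=|d_z|^2+2F\ge0$.

\step{Step 1.} Let $z_0\in[\frac14,8]$ and $\xi=\xi_{z_0e_3,b}$. We claim that
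\begin{equation}\label{width}
\sup_{t\le2b^2}\int\xi^{1/2}|y|^2e+\int_0^{2b^2}\!\!\int\xi^{1/2}q\le Cb^5 .
\end{equation}
By (\ref{id}), $\frac d{dt}\int\psi e\le-\int T:\nabla^2\psi$ for $\psi=\frac12|y|^2\xi^{1/2}$. We have $|\nabla_y\xi|\le|y|\xi/b^2$, $|\xi_z|\le\xi/b$, and $|T_{i3}|\le|\nabla d||d_z|$ for $i=1,2$. Hence $T:\nabla^2\psi\ge\frac12\xi^{1/2}q-Cb^{-2}\psi e$. Initially $\int\psi e\le Cb^5$, because $\psi$ vanishes on $\Gamma_1$ and is exponentially small on the other rays. Gronwall's inequality gives (\ref{width}).

\step{Step 2.} For each $\sigma>0$ there is $\beta\in(0,\frac14)$ such that, for all small $b$ and all such $z_0$,
\begin{equation}\label{core}
\int_0^{2b^2}\!\!\int_{\{|y|\le2\beta b,\ |z-z_0|\le b\}}q\le\sigma b^5 .
\end{equation}
Suppose not. Rescale parabolically by $b$ about $z_0e_3$. Pass to the limit first along each adapted sequence, and then along a sequence $b\to0$. By (\ref{width}), the measures $b^{-2}\xi q\,dxdt$ converge to a finite measure $\nu$ on $\R^3\times[0,2]$. By our assumption, $\nu$ charges the axis $\{y=0\}$.

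Let $\phi$ be the angle about the axis, and put $w=b^{-1}\partial_\phi d$, where $d$ is the limit map for fixed $b$. Then $\sup_t\int\xi^{1/2}|w|^2\le C$. Away from the axis, the energy is locally $O(b^2)$. So by (B), $w$ converges locally uniformly there for $t>0$. Moreover $b^{-1}|\nabla d|^2\to0$ there in $L^\infty_tL^1_{loc}$. The limit $w$ therefore solves the heat equation off the axis. Its initial value is the angular derivative $w_0$ of the linear part of $\omega$, which is again linear.

The function $w-w_0$ has angular mean zero, so we need only test it against functions that are $O(|y|)$. Cutting such a function off at $|y|=\epsilon$ produces an error of at most $C\|w-w_0\|_{L^2(|y|\le2\epsilon)}$, locally, and this tends to zero. So $w-w_0$ solves the heat equation everywhere, with zero data and at most exponential growth. Hence $w=w_0$, and $|w|\le C|y|$.

Now fix $\beta>0$. Let $\chi$ be nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $r=|y|$, define $\Psi(r)$ by $\Psi(0)=0$ and $\Psi'=r\chi(r/\beta)$. Then $r^2\chi\le2\Psi\le4\beta^2$. Let $U=\{\beta\le r\le2\beta\}$. Since $T_{rr}\le\frac12(r^{-2}|\partial_\phi d|^2+q)$,
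$$T:\nabla^2\Psi=\chi q+\frac r\beta\chi'T_{rr}\ge\chi q-C1_U(r^{-2}|\partial_\phi d|^2+q).$$
Repeat Step 1 with $\psi=\Psi\xi$. It gives
$$\int_0^2\!\!\int\chi\xi q\le C\int\Psi\xi e(0)+C\int_0^2\!\!\int_U\xi(r^{-2}|\partial_\phi d|^2+q).$$
Divide by $b^2$ and pass to both limits. Small $t$ and large $|z|$ contribute little by (\ref{width}). Elsewhere on $U$ the angular term converges by (B). We obtain $\nu(\{y=0\})\le C\beta^2+C\nu(U)$. The right side tends to $0$ with $\beta$, a contradiction.

\step{Step 3.} Return to the original variables. Let $\varphi\ge0$ be a bump supported in $[-\frac12,\frac12]$, and put
$$I(z_0)=b^{-3}\int_{b^2}^{2b^2}\!\!\int\varphi\Big(\frac{z-z_0}b\Big)\chi\Big(\frac{|y|}{\beta b}\Big)e .$$
Apply the second identity in (\ref{id}) to $X=\zeta(z)\chi(|y|/\beta b)e_3$, where $\zeta$ has compact support and $b\zeta'=\varphi((z-1)/b)-\varphi((z-z_0)/b)$. Average over $t\in(b^2,2b^2)$. There are three errors.
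\begin{itemize}
\item Replacing $T_{33}$ by $e$ costs $C\sigma b^2$, by (\ref{core}).
\item The term $d_t\cdot d_z$ costs $Cb^{-2}(\sigma b^4)^{1/2}=C\sqrt\sigma$. Here we sum (\ref{core}) along the axis and use that $\int\!\!\int|d_t|^2$ is locally bounded.
\item The lateral derivative of $X$ costs $Cb^{-2}(\beta b)^{-1}(b^4/\beta^2)^{1/2}(b^4)^{1/2}=Cb/\beta^2$, by (\ref{width}).
\end{itemize}
Thus $|I(z_0)-I(1)|\le C\sqrt\sigma+Cb/\beta^2$, and $I(1)$ is at most an absolute constant times $\epsilon_1$. By (\ref{width}), the region $|y|\ge\beta b$ contributes at most $Cb^2/\beta^2$ to the scaled energy.

Choose $\epsilon_1$, then $\sigma$, then $b$ small. Then (B) applies on $B_b(z_0e_3)\times(b^2,2b^2]$ for every $z_0\in[\frac12,4]$. So at time $2b^2$ we have $e\le Cb^{-2}$ for $|y|\le b/2$ and $z\in[\frac12,4]$. Use this bound for $|y|\le b^{3/2}$, and (\ref{width}) for $|y|\ge b^{3/2}$. The other values of $z$ contribute an exponentially small amount. We get $\int\xi_{2e_3,b}\,e(2b^2)\le Cb^2$. Now (\ref{loc}) gives $\mathcal M(2)\le Cb$.\endpf

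\noindent{\bf Proof of Theorem \ref{unstable}}:

\step{Case 1: there is a ray.} For small $r$, interpolate linearly in $B_{8r}\setminus B_{4r}$ between $\omega$ inside and $d_0$ outside. Project the result to $S^2$ from a point of the ball of radius $\frac12$. Averaging over this point, as in \cite{HKL}, we can choose it so that the projected map $d_0^r\in\mathcal X$ has energy at most $Cr$ in $B_{8r}$. Thus $d_0^r=\omega$ on $B_{4r}$, and $d_0^r-d_0\to0$ in $H^1$.

Consider the solution of (\ref{GL}) with initial value $d_0^r$. Away from $\Gamma$ the interpolant is close to $S^2$, where the projection is uniformly Lipschitz. So, by Lemma \ref{cone}, the rescalings by $\rho=2^jr$, $j\ge0$, form an adapted sequence whenever $\rho\to0$ and $\va/r\to0$.

Decrease $\epsilon_1$ so that $\epsilon_1\le\theta_1/10$, and fix $b$ with $Cb<\epsilon_1$. By Lemma \ref{cut} and an argument by contradiction, there is $\rho_*>0$ such that
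$$\mathcal M(\rho)\le\epsilon_1\ \Longrightarrow\ \mathcal M(2\rho)\le\epsilon_1\qquad\hbox{whenever }\rho=2^jr\le\rho_*,\ \va\le\rho_*r .$$
Since $d_0^r=\omega$ on $B_{4r}$, (\ref{loc}) gives $\mathcal M(r)\le Cb^2\le\epsilon_1$. Hence $\mathcal M(\rho)\le\epsilon_1$ for all these $\rho$.

Take $r=2^{-k}\rho_*$ and let $k\to\infty$. Fix a small $\rho=2^{-i}\rho_*$, and put $\ell=b\rho$. The initial energy in $B_{\ell/2}(\rho e_3)$ is at least $\theta_1\ell/2$. At some time before $2\ell^2$, the energy in $B_\ell(\rho e_3)$ is at most $\epsilon_1\ell$. Let $\mathcal D=\int_0^{2\ell^2}\!\int|d_t|^2$. Then (\ref{id}) and (\ref{loc}) give $c\ell\le\mathcal D+C(\mathcal D\ell)^{1/2}$, so $\mathcal D\ge c\ell$. The limit is therefore a weak solution with $E(d(t))\le E(d_0)-c\ell$ for $t\ge2\ell^2$. Since $i$ is arbitrary, this proves the theorem in Case 1.

\step{Case 2: there is no ray.} Now $\omega$ is nonconstant and is not $Qx/|x|$. By (E), there is a map $\tilde\omega$, equal to $\omega$ outside $B_1$, with $\int(e(\tilde\omega)-e(\omega))=-2c_0<0$. Let $d_0^r$ equal $\tilde\omega(x/r)$ on $B_r$ and $d_0$ outside $B_{2r}$. In between, let it be the normalized interpolation of $\omega$ and $d_0$. It satisfies (\ref{rate}) outside $B_r$.

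Start (\ref{GL}) from $d_0^r$ at time $t_0=Lr^2$, where $L$ is a large fixed number. Let $d$ be a limit as $\va\to0$, and put $w=d-\omega$ and $s=t-t_0$.

We first bound $w$ in the region $R_0\sqrt t\le|x|\le\rho_0$, with $R_0$ large and $\rho_0$ small. There the $L^6$ bound in (\ref{rate}) and (\ref{loc}) bound the scaled energy at scale $\sqrt s$ by $C\sqrt s/|x|$. By (B), $d$ is smooth in this region for $s>0$ and continuous up to $s=0$, and $|\nabla d|^2\le C/(|x|\sqrt s)$. Also
\begin{equation}\label{w}
(\partial_t-\Delta)|w|^2+2|\nabla w|^2=(|\nabla d|^2+|\nabla\omega|^2)|w|^2,
\end{equation}
so $(\partial_t-\Delta)|w|\le C|w|/(|x|\sqrt s)$. Put
$$B=e^{K\sqrt s/|x|}\big(e^{-|x|^2/5t}+|x|^\gamma\big).$$
Direct computation gives $(\partial_t-\Delta)B\ge KB/(8|x|\sqrt s)$ in the region, if $K$ is large and $R_0\ge K$. The maximum principle yields
\begin{equation}\label{gauss}
|w|\le C\big(e^{-|x|^2/5t}+|x|^\gamma\big).
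\end{equation}

Let $\phi=t^{-1/2}e^{|x|^2/4t}$ and $R=(\gamma\log(1/t))^{1/2}$. Let $\chi$ be a cut-off function of $|x|/(R\sqrt t)$ that falls from $1$ to $0$ on the shell $S_t=\{1\le|x|/(R\sqrt t)\le1.01\}$. Add the two identities in (\ref{id}), with $\psi=\phi\chi^2$ and $X=\psi x/2t$. Writing $Y=d_t+\frac x{2t}\cdot\nabla d$, we get, for solutions of (\ref{GL}),
$$\frac d{dt}\int\psi e=\int\Big[-\psi|Y|^2+\frac{\psi F}t+\phi e\Big(\partial_t+\frac x{2t}\cdot\nabla\Big)\chi^2-2\phi\chi\,Y\cdot\partial_{\nabla\chi}d\Big].$$
The first and last terms together are at most $\phi|\nabla\chi|^2|\partial_{|x|}d|^2$, and $\partial_{|x|}d=\partial_{|x|}w$. The second term vanishes as $\va\to0$, by Lemma \ref{pot}. For $\omega$, the same identity holds with the third term alone. Since $\omega$ is harmonic and homogeneous, every radial weight $\psi'$ and every sphere-valued $d$ satisfy
\begin{equation}\label{quad}
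\int\psi'(e(d)-e(\omega))=\frac12\int\psi'(|\nabla w|^2-|\nabla\omega|^2|w|^2).
\end{equation}
Put $\mathcal E(t)=\int\psi(e(d)-e(\omega))$ for the limit map. Applying (\ref{quad}) to the third term, and using lower semicontinuity at time $t$, we obtain
$$\mathcal E(t)\le\mathcal E(t_0)+C\int_{t_0}^t\tau^{-3/2}\int_{S_\tau}e^{|x|^2/4\tau}\big(|\nabla w|^2+|w|^2/\tau\big)dx\,d\tau .$$
On a slightly larger shell, $e^{|x|^2/4\tau}\le\tau^{-0.27\gamma}$, while (\ref{gauss}) gives $|w|^2\le C\tau^{0.37\gamma}$. Testing (\ref{w}) with a cut-off on the time intervals $[\tau,1.001\tau]$ controls $\nabla w$. The powers of $R$ are only logarithmic. Hence $\mathcal E(t)\le\mathcal E(t_0)+Ct^{\gamma/20}$ for small $t$, uniformly in $r$.

On $B_r$ we have $e^{|x|^2/4t_0}=1+O(1/L)$. Outside $B_r$ we use (\ref{rate}). Thus, as $r\to0$,
$$\mathcal E(t_0)\le L^{-1/2}(-2c_0+C/L)+o(1).$$
Fix $L$ large. Then $\mathcal E(t)\le-c$ for $t_0\le t\le t_1$, with $c$ and $t_1$ independent of small $r$. By (\ref{quad}), $\int\psi|w|^2|x|^{-2}\ge c$. By (\ref{gauss}), the region $|x|\ge R_1\sqrt t$ contributes less than half of this, if $R_1$ is large and $t_1$ is small. Since $|w|\le2$, it follows that $\int_{B_{R_1\sqrt t}}|w|^2\ge ct^{3/2}$.

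Let $r\to0$. The limit is a weak solution with initial value $d_0$. By (\ref{rate}), it satisfies $\|d(t)-d_0\|_2^2\ge ct^{3/2}$ for small $t$. Hence $\int_0^t\!\int|d_t|^2\ge c\sqrt t$, and (\ref{EI}) finishes the proof.\endpf

\section{Proof of Theorem \ref{main}}

We need two more lemmas.

\begin{lemma}\label{dich}
Let $d_0\in\mathcal X$ and $N>0$. Either some weak solution satisfies $E(d(t))\le E(d_0)-Nt$ for some $t>0$, or $d_0$ is admissible and all its singular points are hedgehogs.
\end{lemma}

\pf Suppose that the first alternative fails. Let $d$ be a limit of solutions $d^k$ of (\ref{GL}) with initial value $d_0$. For each $t>0$,
$$\limsup_k\int_0^t\|d_t^k\|_2^2\le E(d_0)-E(d(t))<Nt .$$
So along a subsequence there are times $t_k\to0$ with $\|d_t^k(t_k)\|_2^2\le N$. The slices $d^k(t_k)$ converge to $d_0$ in $L^2$, and their energies are at most $E(d_0)$. Hence they converge strongly in $H^1$, and $\int F\to0$. Passing to the limit in $\dv(d\times\nabla d)=d\times d_t$ and in the second identity of (\ref{id}) gives (\ref{adm}). Theorem \ref{unstable} then excludes every singular point other than a hedgehog.\endpf

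\begin{lemma}\label{good}
Suppose that $d_0$ is admissible and all its singular points are hedgehogs. Then any limit $d$ of solutions of (\ref{GL}) with initial value $d_0$ has only point defects on $(0,t_1)$, for some $t_1>0$.
\end{lemma}

\pf By (D), hedgehogs are isolated, so there are finitely many, $b_1,\dots,b_m$. Rescalings of $d_0$ about arbitrary centres, at scales tending to $0$, subconverge strongly to a constant or to a translate of some $Qx/|x|$. The Gaussian integral in (A) of such a translate is at most $4\pi$, with equality only when it is centred at the singular point. By (A), the approximations satisfy
\begin{equation}\label{ent}
\mathcal G(x,t;r)\le4\pi+o(1)\qquad\hbox{for }r^2\le t\le t_1,\ \hbox{ as }t_1\to0 .
\end{equation}
A nonconstant harmonic sphere has energy at least $4\pi$. So the limit in (C) has $\mathcal G$ approaching at least $8\pi$ at large scales, which (\ref{ent}) forbids. Thus the energy densities converge in $L^1_{loc}$. By a diagonal argument, the same holds for every sequence of rescalings of $d$.

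Consequently $d(t)$ is admissible for almost every $t$, with $f=d_t$. Also (A) and (B) hold for $d$ and its blow-up limits, with $r$ outside a null set in (A). The Gaussian density $\Theta(x,t)=\lim_{r\to0}\mathcal G(x,t;r)$ is upper semicontinuous, including under blow-up. We use the following fact.
\begin{itemize}
\item[($*$)] Suppose that $d$ is smooth near $\partial B\times I$, for a ball $B$ and an interval $I$, and has nonzero degree on $\partial B$. Then for every $t\in I$ some $x\in B$ has $\Theta(x,t)\ge4\pi$.
\end{itemize}
Indeed, for almost every $t$ the admissible map $d(t)$ is not continuous in $B$. So it has a singular point $x$, of density at least $4\pi$ by Lemma \ref{cone}. This density is the limit of $\mathcal G(x,t+r^2;r)$ as $r\to0$, which is at most $\Theta(x,t)$ by (A). Upper semicontinuity covers the remaining times.

Take $L$ large and $t_1$ small. By (\ref{loc}) and (B), $d$ is smooth where $|x-b_i|\ge L\sqrt t$ for all $i$. There it is uniformly close to $d_0$, so it has degree $\pm1$ about each $b_i$. Fix $t\le t_1$ and $i$. By ($*$) there is $x_0\in B_{L\sqrt t}(b_i)$ with $\Theta(x_0,t)\ge4\pi$. Put $d_r(x,s)=d(x_0+rx,t+r^2s)$. We prove the following for all $r=2^{-j}\sqrt t$, provided $t_1$ is small:
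\begin{itemize}
\item[$(P_r)$] On $\{\frac12\le|x|\le2\}\times[-\frac12,0]$, the map $d_r$ is smooth, and it is within $\frac1{10}$ of some $Qx/|x|$ in the spatial $C^1$ norm.
\end{itemize}
Consider any limit $d_\infty$ of such rescalings as $t\to0$. It has $\mathcal G\le4\pi$ everywhere, by (\ref{ent}). So by (A) it is backward self-similar about every point of density at least $4\pi$, in particular about $(0,0)$.

If $r=\sqrt t$, the value of $d_\infty$ at $s=-1$ is a translate of $Qx/|x|$. Its Gaussian integral about $0$ is at least $4\pi$, so it is centred at $0$. Thus $d_\infty\equiv Qx/|x|$, and (B) gives $(P_{\sqrt t})$ for small $t$. It also shows that $d$ is smooth at time $t$ for $\sqrt t/2\le|x-x_0|\le3L\sqrt t$.

Suppose next that, along a sequence $t\to0$, $(P_{2r})$ holds and $(P_r)$ fails. The limit $d_\infty$ of $d_r$ is defined for $s>-4$. It is smooth, with degree $\pm1$, on $\{1<|x|<4\}\times(-2,0)$. By ($*$) it has a second point $(x_1,-\frac12)$ of density $4\pi$. The slices $\Sigma_s$ of its singular set are nonempty, and self-similarity shows that they are compact. For $-4<s<-\frac12$ and some compact set $\Sigma'$,
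$$\Sigma_s=\sqrt{-s}\,\Sigma_{-1}=x_1+\sqrt{-s-\tfrac12}\,\Sigma'.$$
Comparing diameters shows that $\Sigma_s$ is a single point. Comparing positions then gives $x_1=0$ and $\Sigma_s=\{0\}$. Subtracting the two self-similarity equations shows that $d_\infty$ is static and homogeneous. It is stationary and has degree $\pm1$, so it is $Qx/|x|$ by (E). Now (B) gives $(P_r)$, a contradiction.

Hence $a_i(t):=x_0$ is the only singular point near $b_i$ at time $t$. It has degree $\pm1$, and $|\nabla d|\le C/|x-a_i(t)|$. Property $(P_r)$ also confines $a_i(t')$ to $B_r(a_i(t))$ for $t-r^2/2\le t'\le t$. So $a_i$ is locally $C^{1/2}$. When $d(t)$ is admissible, the gradient bound excludes rays in Lemma \ref{cone}. The limit $\omega$ is then stationary and of degree $\pm1$, so $a_i(t)$ is a hedgehog by (E).\endpf

\noindent{\bf Proof of Theorem \ref{main}}: Fix $N>E(d_0)/\eta$. By Lemmas \ref{dich} and \ref{good}, each $v\in\mathcal X$ is the initial value of a weak solution on some interval $[0,\sigma]$, $\sigma>0$, of one of two kinds:
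\begin{itemize}
\item {\it fast}: $E(d(\sigma))\le E(v)-N\sigma$;
\item {\it regular}: $d$ has only point defects on $(0,\sigma)$.
\end{itemize}
We join such pieces by transfinite recursion. Put $t_0=0$. If $d$ is defined on $[0,t_\alpha]$, continue it by a piece starting from $d(t_\alpha)$, and let $t_{\alpha+1}$ be the end time. At a limit ordinal $\alpha$, put $t_\alpha=\sup_{\beta<\alpha}t_\beta$. If $t_\alpha$ is finite, (\ref{EI}) shows that $d(t)-d_0$ converges in $L^2$ as $t\nearrow t_\alpha$. The limit defines $d(t_\alpha)\in\mathcal X$. By lower semicontinuity, (\ref{EI}) persists and $E(d(t_\alpha))\le\inf_{\beta<\alpha}E(d(t_\beta))$.

A strictly increasing family of real numbers is countable. So $t_\alpha=\infty$ at some countable ordinal. The resulting map is absolutely continuous in time with values in $d_0+L^2$, and it solves (\ref{HF}) at almost every time. It is therefore a global weak solution.

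Let $\mathcal T$ be the union of the open regular intervals. Its complement consists of the fast intervals and a countable set. The energies $E(d(t_\alpha))$ do not increase, and each fast interval lowers them by at least $N$ times its length. Hence
$$|(0,\infty)\setminus\mathcal T|\le E(d_0)/N<\eta .$$
This proves the theorem.\endpf

\noindent{\bf Proof of Corollary \ref{cor}}: On a compact subinterval of $\mathcal T$, the graph of a $C^{1/2}$ curve is covered by $O(r^{-2})$ parabolic cylinders of radius $r$. This gives the first assertion. For the second, take the classical solution on $[0,T_*)$ as the first piece of the recursion. It is a regular piece with $m=0$. If $T_*<\infty$, it has a limit in $\mathcal X$ at $T_*$, as at a limit ordinal above, and the recursion continues from there.\endpf

\end{document}
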